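\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\KK}{\textsf{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}

\begin{document}

\title{{\bf An integral Jugendtraum: rings of integers generated by ray class invariants and singular moduli}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is shown that the primitive $\fm$-division values of one fixed elliptic function generate the full ring of integers of the ray class field modulo $\fm$ over the integers of the imaginary quadratic field $K$.  This holds for every $K$ and every $\fm$, unless $\fm$ is a prime power times an ideal of absolutely bounded norm.  Generators follow for the ring of integers of every finite abelian extension of $K$.  It is also shown that the singular moduli generate the integers of the Hilbert class field away from a finite set of primes which does not depend on $K$.  Outside a very sparse set of fields, the primes at which they fail to do so are determined exactly; all of them divide the order of the Monster.
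\end{abstract}

\section{Introduction.}
\label{sec:1}

Let $K$ be an imaginary quadratic field, $\Sigma$ its Hilbert class field and $\KK_\fm$ its ray class field modulo $\fm$.  Write $R_L$ for the ring of integers of a number field $L$.  Hasse \cite{h} proved that $\KK_\fm = K(j(\fk),\tau(\fk^*))$, where $\tau(\fk^*)$ is the division value of Weber's function belonging to a ray class $\fk^*$, and he asked whether $j(\fk)$ can be omitted.  Sugawara \cite{su} showed that it can for most $\fm$.  After further cases had been treated in \cite{ksy}, Morton \cite{m} settled all conductors $\fm \neq 1$.  Jung, Koo and Shin \cite{jks} have since given a second proof, together with generators of the intermediate fields.  The result says that Hasse's ray class equation is irreducible over $K$, just as the cyclotomic equation is irreducible over $\Q$. \medskip

The cyclotomic equation has a second and stronger property: its roots generate the whole ring of integers.  The search for an elliptic analogue was taken up by Cassou-Nogu\`es and Taylor \cite{ct} and by Schertz \cite[Ch. 7]{sch}; see also \cite{cf}.  These authors describe $R_{\KK_\fm}$ over $R_\Sigma$, so that $R_\Sigma$ is taken as given, much as $j(\fk)$ is in Hasse's theorem.  In this paper I take up Hasse's question for rings of integers, and replace $R_\Sigma$ by $R_K$. \medskip

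The difficulty lies at the primes which do not split in $K$.  At these primes curves from different ideal classes can have the same reduction, and this gives the class equation the large discriminant studied by Gross and Zagier \cite{gz1}.  In fact no bounded number of generators can suffice.  If $\fm = (N)$ and $p \nmid N$ is inert, then $\KK_\fm$ has at least $h = [\Sigma:K]$ primes over $p$, each of norm at most $p^{2N}$, so at least $\log h/(2N\log p)$ generators are needed.  The right question is therefore whether the roots of one ray class equation, taken together, generate the integers. \medskip

I use the function
\begin{equation}
\label{eqn:1.1}
u(z,\fa) = \frac{\wp(2z,\fa)-\wp(z,\fa)}{\wp(3z,\fa)-\wp(z,\fa)},
\end{equation}
in which $\wp$ may be replaced by $\tau$ when $g_2g_3 \neq 0$.  If the curve $\C/\fa$ is put into Tate normal form $Y^2+a_1XY+a_2Y = X^3+a_2X^2$, with $z$ at $(0,0)$, then $u = a_2/(a_1-1)$.  For $\fm \nmid 12$ and a ray class $\fk^*$ modulo $\fm$ containing the integral ideal $\mathfrak{r}$, put
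$$u(\fk^*) = u(1,\fm\mathfrak{r}^{-1}).$$
By the main theorem of complex multiplication, these numbers lie in $\KK_\fm$ and are conjugate over $K$.  By the {\it $\fp$-free part} of $\fm$ I mean its largest divisor prime to $\fp$. \bigskip

\noindent {\bf Main Theorem.} {\it There is an absolute constant $C$ with the following property.  Let $K$ be any imaginary quadratic field and $\fm$ an ideal whose $\fp$-free part has norm greater than $C$, for every prime ideal $\fp$.  Then the numbers $u(\fk^*)$ are units, and
$$R_{\KK_\fm} = R_K[\,u(\fk^*) : \fk^* \ \textrm{a ray class modulo} \ \fm\,].$$
For arbitrary $\fm$, the same conclusions hold after localizing at any $\fp$ for which the $\fp$-free part of $\fm$ has norm greater than $C$.} \bigskip

\noindent {\bf Corollary.} {\it Let $L$ be any finite abelian extension of $K$, and let $\fm$ be a multiple of its conductor which is a product of two coprime ideals of norm greater than $C$.  Then $R_L$ is generated over $R_K$ by the coefficients of the polynomial
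$$N_{\KK_\fm/L}\Big(T_0+\sum_{\fk^*} u(\fk^*)\,T_{\fk^*}\Big)$$
in the indeterminates $T_0, T_{\fk^*}$.} \bigskip

Some condition on $\fm$ is necessary.  If the $\fp$-free part of $\fm$ has norm $5$, for example, then every $u(\fk^*)$ is congruent to $1$ modulo every prime over $\fp$.  For $\fm = 1$ the natural generators are the singular moduli, and here the failure can be described exactly.

\begin{thm}
\label{thm:1}
Let $i(K)$ be the index in $R_\Sigma$ of the ring generated over $R_K$ by the $h$ singular moduli $j(\fk)$.

(a) The prime factors of $i(K)$ are bounded by an absolute constant.

(b) For all $K$ outside an exceptional set, a prime $p$ divides $i(K)$ if and only if
\begin{align}
\label{eqn:1.2} & p \ \textit{is inert and} \ p \in \{2,3,5,7,13\}, \ \textit{or}\\
\label{eqn:1.3} & p \ \textit{is ramified and} \ p \in \{2,3,5,7,11,13,17,19,23,29,31,41,47,59,71\}.
\end{align}
The number of exceptional fields with $|d_K| \le X$ is $O(\log\log\log X)$.

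(c) The mixing statement {\rm (M)} of Section \ref{sec:6.2} implies that the exceptional set is finite.
\end{thm}

The primes in \eqref{eqn:1.3} are those dividing the order of the Monster \cite{o}.  Statement (M) is a case of the mixing conjecture of Michel and Venkatesh \cite{mv}, a proof of which is given in a very recent preprint of Kim \cite{kim}.  I have not checked that proof, and nothing but part (c) uses (M). \medskip

The method is as follows.  If one of these rings is not maximal at $\fp$, then, ramification aside, some automorphism $\sigma \neq 1$ fixes {\it all} of the invariants modulo a prime over $\fp$.  This forces each of the $h$ curves $E$ to have the same reduction as $E^\sigma$.  In Section \ref{sec:4} I show that there are fewer than $h$ isomorphisms of the required kind.  The parametrization of these isomorphisms goes back to Gross and Zagier \cite{gz1,gz2}, and the idea of estimating the resulting sum by a sieve is Khayutin's \cite{kh}.  What is needed here is a bound which is uniform in $K$, $\fp$, $\fm$ and $\sigma$ at once.  Section \ref{sec:5} recovers the isomorphisms from the values of $u$ and proves the Main Theorem.  Section \ref{sec:6} treats the small primes in Theorem \ref{thm:1} by means of central $L$-values. \medskip

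The uniformity in $K$ rests on the zero-free half-plane for Dirichlet $L$-functions proved in \cite{oa}, which is recalled in Section \ref{sec:3}.  The constant $C$ is effective, but I have not computed it.

\section{Reduction modulo a prime.}
\label{sec:2}

From now on $K$ has discriminant $-d$, quadratic character $\chi$ and ring of integers $R = R_K = \Z[\theta]$, where $\theta-\bar\theta = \sqrt{-d}$.  The letter $\ell$ denotes a rational prime.  Fix a prime ideal $\fp$ of $K$ over $p$ and a prime $\fP$ of $\overline{\Q}$ over $\fp$.  Let $W$ be the ring of integers in the completed maximal unramified extension of $K_\fp$.  For a finite abelian extension $L/K$ we have
$$R_L \otimes_R W = \prod_i W_i,$$
where the $W_i$ are discrete valuation rings, totally ramified over $W$.  The factors correspond to the cosets of the inertia group of $\fp$.  A subscript $(\fp)$ denotes localization.

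\begin{lem}
\label{lem:1}
An $R_{(\fp)}$-subalgebra $A$ of $R_{L,(\fp)}$ is equal to $R_{L,(\fp)}$ if and only if

(a) the residue maps $A \rightarrow W_i \rightarrow \overline{\mathbb{F}}_p$ are pairwise distinct, and

(b) the image of $A$ generates each $W_i$ over $W$.
\end{lem}

\begin{proof}
Equality can be tested after tensoring with $W$.  The finite $W$-algebra $A \otimes W$ is a product of local rings.  Condition (a) says that it contains all the idempotents of $\prod W_i$, and (b) then says that its factors are the $W_i$.
\end{proof}

Suppose that $A$ is stable under $\Gal(L/K)$.  Call $\sigma \in \Gal(L/K)$ a {\it period} of $A$ if $\gamma^\sigma \equiv \gamma$ (mod $\fP$) for all $\gamma \in A$.  Then (a) says that every period lies in the inertia group of $\fp$. \medskip

By a {\it CM curve} I mean an elliptic curve $E$ over $\overline{\Q}$ with $\End(E) = R$, normalized so that $\kappa \in R$ acts on differentials by $\kappa$.  Its good reduction modulo $\fP$ is written $\bar E$.  The following facts are classical \cite{d}, \cite[Ch. II]{si}.  Reduction preserves the degrees of isogenies.  It kills $E[\fp^r]$ and is injective on $E[\fn]$ for $\fn$ prime to $\fp$.  The algebra $\End(\bar E)\otimes\Q$ is $K$ if $p$ splits, and otherwise it is the quaternion algebra ramified at $p$ and $\infty$.  The group $\Gal(\KK_\fm/K)$ acts simply transitively on the isomorphism classes of pairs $(E,P)$, where $P$ has annihilator $\fm$, and the Artin symbol of $\fb$ takes $E$ to $E/E[\fb]$.

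\begin{lem}
\label{lem:2}
If $E, E'$ are CM curves, every $R$-linear homomorphism $\bar E \rightarrow \bar E'$ is the reduction of a homomorphism $E \rightarrow E'$.  If $p$ splits in $K$, every homomorphism $\bar E \rightarrow \bar E'$ is $R$-linear.
\end{lem}

\begin{proof}
The field $K$ is its own commutant in $\End(\bar E)\otimes \Q$.  Hence the $R$-linear maps form a lattice containing $\Hom(E,E')$ with some finite index $i$.  The degree is an integral binary quadratic form on this lattice, of discriminant $-d/i^2$.  Since $-d$ is fundamental, $i = 1$.  If $p$ splits, then $\Hom(E,E')$ spans $\Hom(\bar E,\bar E')\otimes\Q$, which gives the second assertion.
\end{proof}

\section{Sums over the values of a quadratic polynomial.}
\label{sec:3}

By \cite[Thm. 1.1]{oa}, no Dirichlet $L$-function has a zero with $\mathrm{Re}\, s > 7/8$.  For a nonprincipal character $\eta$ modulo $q$, the explicit formula then gives $\sum_{\ell \le x}\eta(\ell)\log \ell \ll x^{7/8}\log^2 qx$.  It follows that
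\begin{equation}
\label{eqn:3.1}
\sum_{z < \ell \le z'} \frac{\eta(\ell)}{\ell} \ll 1, \quad \textrm{for} \ z' > z \ge \tfrac{1}{10}\log q,
\end{equation}
by partial summation for $\ell > (\log q)^{17}$ and by Mertens' theorem for the remaining $\ell$.  In particular,
\begin{equation}
\label{eqn:3.2}
\frac{h}{\sqrt d} \asymp L(1,\chi) \asymp \exp\Big(\sum_{\ell \le d}\frac{\chi(\ell)}{\ell}\Big) \gg \frac{1}{\log\log 3d}.
\end{equation}

Let $\sigma_0(n)$ be the number of divisors of $n$ and $\omega(n)$ the number of its prime factors, and put $\beta(n) = \prod_{\ell \mid n}(1+1/\ell)$.  Implied constants in Sections \ref{sec:3}--\ref{sec:5} are absolute, except for their dependence on $\varepsilon$.  In the next two lemmas $F \in \Z[x]$ is a primitive quadratic polynomial with nonzero discriminant, and $\rho(m)$ is the number of its roots modulo $m$.

\begin{lem}
\label{lem:3}
An interval of length $H$ contains at most $2^{\omega(m)}(H/\sqrt m+1)$ integers $x$ with $m \mid F(x)$, and $\rho(m) \le 2^{\omega(m)}\sqrt m$.  Furthermore, $\rho(\ell) \le 2$, and $\rho(\ell^v) \le 2$ for all $v$ if $\ell^2 \nmid \mathrm{disc}(F)$.
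\end{lem}

\begin{proof}
Among any three roots modulo $\ell^v$, two are congruent modulo $\ell^{\lceil v/2\rceil}$.  For otherwise Lagrange's interpolation formula would show that $\ell$ divides all the coefficients of $F$.  So the roots lie in at most two classes modulo $\ell^{\lceil v/2\rceil}$, which gives all but the last assertion.  That one follows from $F'(x)^2 \equiv \mathrm{disc}(F)$ (mod $F(x)$) and Hensel's lemma.
\end{proof}

The next lemma is proved by the method of Erd\H{o}s \cite{e}; bounds of the same kind are in \cite{he}.  The proof is included because the dependence on $F$ is essential.

\begin{lem}
\label{lem:4}
Let $g$ be multiplicative with $0 \le g \le \sigma_0$, and let $\Delta$ be the product of the primes whose squares divide $\mathrm{disc}(F)$.  Let $\mathcal{I}$ be a set of integers in an interval of length $H \ge 2$, on which $0 < F \le H^{10}$.  Then
$$\sum_{x \in \mathcal{I}} g(F(x)) \ll H\,\beta(\Delta)^{O(1)} \exp\Big(\sum_{\ell \le H}\frac{\rho(\ell)(g(\ell)-1)}{\ell}\Big).$$
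\end{lem}

\begin{proof}
Put $z = H^{1/10}$, so that $F \le z^{100}$.  The right side is $\gg H(\log H)^{-2}$ and $g(F(x)) \ll H^\varepsilon$.  We may therefore discard any set of $O(Hz^{-1/8})$ values of $x$. \medskip

Let $m, w \le z$.  By the upper bound sieve \cite[Thm. 2.2]{hr}, applied in each class modulo $m$, the number of $x$ for which $m \mid F(x)$ and every prime factor $\ell \le w$ of $F(x)$ divides $m$ is
\begin{equation}
\label{eqn:3.3}
\ll H\,\frac{\rho(m)\beta(m)^2}{m}\exp\Big(-\sum_{\ell \le w}\frac{\rho(\ell)}{\ell}\Big).
\end{equation}
Also, if $0 \le \kappa \le \min(1/10,\,200/\log w')$ and $m$ runs over the integers with no prime factor above $w'$, then
\begin{equation}
\label{eqn:3.4}
\sum_m \frac{g(m)\rho(m)\beta(m)^2}{m^{1-\kappa}} \ll \beta(\Delta)^{O(1)}\exp\Big(\sum_{\ell \le w'}\frac{g(\ell)\rho(\ell)}{\ell}\Big).
\end{equation}
To see this, expand the left side as an Euler product and note that $\sum_{\ell \le w'}(\ell^\kappa-1)/\ell \ll 1$.  By Lemma \ref{lem:3}, the powers $\ell^v$ with $v \ge 2$ contribute $O(\ell^{-9/5})$ to the factor at $\ell \nmid \Delta$, and $O(1/\ell)$ to the factor at $\ell \mid \Delta$. \medskip

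Now list the exact prime power divisors of $F(x)$ in increasing order of the primes.  Let $m$ be the longest initial product which is at most $z$, write $F(x) = mm'$, and let $\ell_0$ be the least prime factor of $m'$.  If $m' = 1$ or $\ell_0 > z^{1/8}$, then $g(m') \le 2^{800}$.  For these $x$ the required bound follows from \eqref{eqn:3.3} and \eqref{eqn:3.4}, with $w = z^{1/8}$, $w' = z$ and $\kappa = 0$. \medskip

If $\ell_0 \le z^{1/8}$ and $m \le z^{1/2}$, then $F(x)$ is divisible by a power of $\ell_0$ lying between $z^{1/2}$ and $z$.  By Lemma \ref{lem:3} there are $O(z^{1/8}\cdot Hz^{-1/4})$ such $x$, and we discard them. \medskip

In the remaining case $m > z^{1/2}$ and $z^{1/(s+1)} < \ell_0 \le z^{1/s}$ for an integer $s \ge 8$, and $m$ has no prime factor above $z^{1/s}$.  If $z^{1/s} < e^{2000}$, there are only $(\log H)^{O(1)}$ possibilities for $m$.  Each of them divides $O(Hz^{-1/4})$ values $F(x)$, and we discard these also.  Otherwise, take $w = z^{1/(s+1)}$, $w' = z^{1/s}$ and $\kappa = 200s/\log z$.  Then
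$$g(m') \le 2^{100(s+1)}, \qquad 1 \le e^{-100s}m^\kappa, \qquad \exp\Big(\sum_{w<\ell\le H}\frac{\rho(\ell)}{\ell}\Big) \ll s^2.$$
By \eqref{eqn:3.3} and \eqref{eqn:3.4}, these $x$ contribute $O(s^2(2/e)^{100s})$ times the required bound.  Summing over $s$ proves the lemma.
\end{proof}

\section{Isomorphisms between supersingular reductions.}
\label{sec:4}

In this section $p$ does not split in $K$.  Let $\fb$ be an integral ideal of least norm $a$ in its class.  Then $\fb$ is primitive (divisible by no rational integer greater than $1$) and $a \le \sqrt{d/3}$.  The case $\fb = R$ is allowed.  Let $E = \C/\Lambda$ run through representatives of the $h$ classes of CM curves, and put $E' = E/E[\fb] = \C/\fb^{-1}\Lambda$.  For each $E$ we have $\Hom(E,E') = \fb^{-1}$.  In a basis of $\fb^{-1}$ beginning with $1$, the degree is a primitive form
$$Q(x,y) = ax^2+bxy+cy^2, \quad b^2-4ac = -d.$$

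For an isomorphism $\alpha: \bar E \rightarrow \bar E'$ put
$$\alpha_+ = \theta\alpha-\alpha\bar\theta, \qquad \alpha_- = \theta\alpha-\alpha\theta.$$
The space $\Hom(\bar E,\bar E')\otimes\Q$ is the direct sum of its $K$-linear and $K$-antilinear parts, each of dimension $1$ over $K$.  These are orthogonal for the degree, being the eigenspaces of conjugation by $\sqrt{-d}$.  The maps $\alpha_+$ and $\alpha_-$ are $\sqrt{-d}$ times the two components of $\alpha$.  By Lemma \ref{lem:2}, $\alpha_+$ is an element of $\fb^{-1}$.  If $(x,y)$ are its coordinates, then
\begin{equation}
\label{eqn:4.1}
n = \deg\alpha_- = d-Q(x,y).
\end{equation}
Since $\theta$ acts by the same scalar on the tangent spaces of $\bar E$ and $\bar E'$, the differential of $\alpha_-$ vanishes.  Hence
\begin{equation}
\label{eqn:4.2}
p \mid \deg\alpha_-.
\end{equation}

For a multiple $M$ of $p$, let $I(\fb,M)$ be the number of pairs $(E,\alpha)$ for which $\alpha$ is not $R$-linear and $M \mid \deg\alpha_-$.

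\begin{prop}
\label{prop:1}
We have $I(\fb,M) \ll hM^{-1/1000}$, uniformly in $K$, $p$, $\fb$ and $M$.
\end{prop}

We first count the pairs with a given $\alpha_+$.

\begin{lem}
\label{lem:5}
Let $n = d-Q(x,y) > 0$.  The number of pairs $(E,\alpha)$ with coordinates $(x,y)$ is at most $6\prod_{\ell^v \| n} g_0(\ell^v)$, where $g_0(\ell^v) = v+1$, $2$ or $1$ according as $\ell$ is split, ramified or inert.  There are no such pairs unless the Hilbert symbols satisfy
\begin{equation}
\label{eqn:4.3}
(-d,-an)_\ell = 1 \quad \textit{for all} \ \ell \neq p.
\end{equation}
\end{lem}

\begin{proof}
Fix one such pair $(E,\alpha)$.  Composing $\alpha_-$ with the dual of the natural isogeny $E \rightarrow E'$ gives an antilinear endomorphism of $\bar E$ with square $-an$.  Thus $\End(\bar E)\otimes\Q$ is the quaternion algebra $(-d,-an)$, which proves \eqref{eqn:4.3}. \medskip

Let $(E_1,\alpha_1)$ be another such pair.  Choose an isogeny $\phi: E \rightarrow E_1$, and let $\phi': E' \rightarrow E_1'$ be multiplication by the same complex number.  Then $\phi'^{-1}\alpha_1\phi$ has the same linear part and the same degree as $\alpha$.  Their antilinear parts therefore differ by an element of $K$ of norm $1$.  Replacing $\phi$ by $\phi\gamma$, with $\gamma \in R$, multiplies this element by $\bar\gamma/\gamma$.  By Hilbert's Theorem 90 we may assume that
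$$\alpha_1\phi = \phi'\alpha.$$
After dividing $\phi$ by an integer, its kernel is $E[\fa]$ for a primitive ideal $\fa$.  This ideal determines $E_1$, and it determines $\phi$ up to a unit of $R$.  So each $\fa$ accounts for at most $6$ pairs. \medskip

Since $R/\fa$ is cyclic, $\theta-k \in \fa$ for some $k \in \Z$.  Thus $\theta-k = \mu\phi$ on $E$ and $\theta-k = \mu'\phi'$ on $E'$, for isogenies $\mu, \mu'$.  This gives
$$\alpha_- = (\theta-k)\alpha-\alpha(\theta-k) = (\mu'\alpha_1-\alpha\mu)\phi.$$
Hence $N\fa \mid n$, and $\alpha_-$ kills $\bar E[\fa]$.  This leaves one possibility for the $\ell$-part of $\fa$ if $\ell$ is inert or $\ell \nmid n$, and at most two if $\ell$ is ramified.  Suppose that $(\ell) = \fl\bar\fl$ splits, and that $\fl^i$ and $\bar\fl^{i'}$ both occur as $\ell$-parts.  Then $\alpha_-$ kills a group of order $\ell^{i+i'}$, so $i+i' \le v$.  There are thus at most $v+1$ possibilities.
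\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:1}]
By \eqref{eqn:4.1}, $I(\fb,M) = 0$ for $M > d$.  So we may assume that $M \le d$ and that $d$ is large.  By \eqref{eqn:3.2}, contributions which are $O(d^{1/2-1/500})$ may then be ignored. \medskip

For fixed $y$ put $F(x) = d-Q(x,y)$ and $D = y^2-4a$.  Then
\begin{equation}
\label{eqn:4.4}
-4aF(x) = (2ax+by)^2+dD, \qquad \mathrm{disc}(F) = -dD.
\end{equation}
The condition $F(x) > 0$ forces $D < 0$ and confines $x$ to an interval of length $H_0 = 2\sqrt{d/a} \ge d^{1/4}$. \medskip

The content of $F$ is $e = e(y) = \gcd(a,d,y)$.  Indeed, a prime dividing the content divides $a$.  It also divides $y$, since otherwise it would divide $b$, $d$ and $c$.  It therefore divides $d$, and a ramified prime divides $a$ only once.  Note that
\begin{equation}
\label{eqn:4.5}
\sum_{y^2<4a} (M,e(y))^{1/2} \le \sum_{k \mid (M,a)} k^{1/2}\Big(\frac{4\sqrt a}{k}+1\Big) \ll \sigma_0(M)\sqrt a.
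\end{equation}

If $M > d^{1/200}$, apply Lemma \ref{lem:3} to $F/e$ and the modulus $M/(M,e)$.  With Lemma \ref{lem:5} and \eqref{eqn:4.5} this gives $I(\fb,M) \ll d^\varepsilon(\sqrt{d/M}+\sqrt a)$, which may be ignored.  Assume then that $M \le d^{1/200}$.  The number of $y$ with $e(y) > d^{1/200}$ is at most
$$\sum_{k \mid a, \ k > d^{1/200}}\Big(\frac{4\sqrt a}{k}+1\Big) \ll \sqrt a\, d^{-1/400+\varepsilon}.$$
Each of them contributes $O(H_0d^\varepsilon)$, so these $y$ may also be ignored. \medskip

Fix one of the remaining $y$, and let $\chi_D = \left(\frac{D}{\cdot}\right)$.  We need three consequences of \eqref{eqn:4.3} for $n = F(x)$ and a prime $\ell \nmid 2M$. \smallskip

(i) If $\ell$ is inert, then $\ell \nmid a$, and $\ell$ divides $n$ to an even power. \smallskip

(ii) Let $\ell \mid d$, $\ell \nmid aD$ and $\ell \mid n$.  By \eqref{eqn:4.4}, $-4an/(dD) \equiv 1$ (mod $\ell$).  So \eqref{eqn:4.3} says that $(-d,dD)_\ell = \chi_D(\ell)$ is equal to $1$. \smallskip

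(iii) Let $\ell \mid e$.  Then $\ell \mid b$ and $n/\ell \equiv d/\ell-(a/\ell)x^2$ (mod $\ell$).  By \eqref{eqn:4.3}, this residue is zero or has a prescribed quadratic character.  This confines $x$ to at most $(\ell+3)/2$ classes modulo $\ell$. \medskip

Let $e'$ be the product of the primes in (iii), and let $q = Me' \le d^{1/100}$.  By (iii) and Lemma \ref{lem:3}, the proportion of the classes modulo $q$ in which $x$ can lie is
\begin{equation}
\label{eqn:4.6}
\ll M^\varepsilon\Big(\frac{(M,e)}{M}\Big)^{1/2}\,2^{-\omega(e')}\beta(e')^3.
\end{equation}
On such a class write $F(x_0+qt) = e_1F_1(t)$, with $F_1$ primitive.  Substituting $t = (x-x_0)/q$ shows that $e_1 \mid eq^2$.  Define a multiplicative function $g$ by
$$g(\ell^v) = \begin{cases}
v+1, & \ell \mid 2M,\\
1, & \ell \mid e',\\
0, & \ell \nmid 2M, \ \ell \ \textrm{inert}, \ v = 1,\\
1+\chi_D(\ell), & \ell \nmid 2MaD, \ \ell \mid d, \ v = 1,\\
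g_0(\ell^v), & \textrm{otherwise}.
\end{cases}$$
By Lemma \ref{lem:5}, (i) and (ii), the number of pairs with coordinates $(x_0+qt,y)$ is
\begin{equation}
\label{eqn:4.7}
\ll M^\varepsilon\, 2^{\omega(e')}g(F_1(t)).
\end{equation}

We apply Lemma \ref{lem:4} to $F_1$, with $H = H_0/q \ge d^{0.24}$.  Since $e' \mid D$, every prime factor of $q\Delta$ divides $2MD$.  For $\ell \nmid 2MD$ we have the following values.
$$\begin{array}{l|c|c|c}
 & \rho(\ell) & g(\ell)-1 & \rho(\ell)(g(\ell)-1)\\ \hline
\ell \nmid a, \ \ell \nmid d & 1+\chi(\ell)\chi_D(\ell) & \chi(\ell) & \chi(\ell)+\chi_D(\ell)\\
\ell \nmid a, \ \ell \mid d & 1 & \chi_D(\ell) & \chi(\ell)+\chi_D(\ell)\\
\ell \mid a, \ \ell \nmid d & 1 & 1 & \chi(\ell)\\
\ell \mid a, \ \ell \mid d & 0 & 1 & \chi(\ell)
\end{array}$$
(In the last two lines $\ell \nmid y$, and $F$ reduces to a linear polynomial and to a nonzero constant, respectively.)  Thus Lemma \ref{lem:4}, \eqref{eqn:3.2}, \eqref{eqn:4.6} and \eqref{eqn:4.7} show that the contribution of $y$ is
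\begin{equation}
\label{eqn:4.8}
\ll \frac{hM^\varepsilon}{\sqrt a}\Big(\frac{(M,e)}{M}\Big)^{1/4}w(y), \quad w(y) = \beta(D)^{c_1}\exp\Big(\sum_{\ell \le d, \ \ell \nmid a}\frac{\chi_D(\ell)}{\ell}\Big),
\end{equation}
where $c_1$ is absolute.  Here the exponent $1/2$ in \eqref{eqn:4.6} has been weakened to $1/4$. \medskip

It remains to average $w(y)^2$.  The character $\chi_D$ is nonprincipal, with modulus at most $4a$.  Put $z = \frac{1}{10}\log 4a$.  By \eqref{eqn:3.1}, and because $aD$ has $O(z)$ prime factors, the primes $\ell > z$ change $w(y)$ by a bounded factor.  The factor of $w(y)^2$ at an odd prime $\ell \le z$ depends only on $y$ modulo $\ell$.  Its mean is $1+O(\ell^{-2})$, because $\ell \mid D$ for at most two classes, and $\sum_{y \bmod \ell}\big(\frac{y^2-4a}{\ell}\big) = -1$ when $\ell \nmid a$.  As $\prod_{\ell \le z}\ell \le 4^z \le 2\sqrt a$, we obtain
$$\sum_{y^2<4a}w(y)^2 \ll \sqrt a.$$
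By this, \eqref{eqn:4.5} and Cauchy's inequality, the sum of \eqref{eqn:4.8} over $y$ is $O(hM^{-1/5})$.  This proves the proposition.
\end{proof}

\section{The case $\fm \neq 1$.}
\label{sec:5}

On an elliptic curve $E$ over an algebraically closed field, the function \eqref{eqn:1.1} is
\begin{equation}
\label{eqn:5.1}
u(P) = \frac{X(2P)-X(P)}{X(3P)-X(P)} = \frac{\psi_3(P)^3}{\psi_2(P)^3\,\psi_4(P)},
\end{equation}
where the $\psi_k$ are the division polynomials of any Weierstrass model.  Away from $O$, the function $\psi_k$ is regular and vanishes exactly on $E[k]$.  If the characteristic does not divide $k$, these zeros are simple and the pole at $O$ has order $k^2-1$.  Otherwise the order of the pole is smaller. \medskip

It follows that in characteristic different from $3$, the zeros of $u$ are the points of $E[3]-\{O\}$, each with multiplicity $3$.  In characteristic $3$ the poles of $u$ are the points of $E[4]-\{O\}$, three with multiplicity $4$ and twelve with multiplicity $1$.  In every characteristic, therefore, $u: E \rightarrow \mathbb{P}^1$ is separable of degree $24$.

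\begin{lem}
\label{lem:6}
Let $Z \subset E \times E'$ be the curve $u(P) = u(P')$.  Any irreducible component $Y$ of $Z$ which is a translate of an elliptic curve is the graph of an isomorphism of elliptic curves $E \rightarrow E'$.
\end{lem}

\begin{proof}
The projections $\pi, \pi'$ of $Y$ satisfy $u \circ \pi = u \circ \pi'$.  So they are nonconstant and have the same degree.  Let $k = 4$ in characteristic $3$, and $k = 3$ otherwise.  By the above,
$$\pi^{-1}(E[k]-\{O\}) = \pi'^{-1}(E'[k]-\{O\}).$$
The set $\pi^{-1}(E[k])$ is a coset of a finite subgroup, and the displayed set fills more than half of it.  It is therefore the smallest coset containing the displayed set.  The same is true of $\pi'^{-1}(E'[k])$, and so $\pi^{-1}(O) = \pi'^{-1}(O)$.  Choose the origin of $Y$ in this set.  Then $\pi$ and $\pi'$ are isogenies with the same points in their kernels, and hence with the same inseparable degree.  Thus $\pi' = \alpha\pi$ for an isomorphism $\alpha$.
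\end{proof}

We shall use the estimate $\varphi(\fn) \gg N\fn/(\log\log N\fn)^2$ for large $N\fn$, which is uniform in $K$.

\begin{lem}
\label{lem:7}
Let $P, P'$ be points with annihilator $\fn$ on the reductions $\bar E, \bar E'$ of two CM curves, and suppose that $u(kP) = u(kP')$ for all $k \in (R/\fn)^\times$.  If $N\fn$ exceeds an absolute constant, there is an isomorphism $\alpha: \bar E \rightarrow \bar E'$ such that $\alpha(kP) = kP'$ for at least $\varphi(\fn)/24$ of these $k$.
\end{lem}

\begin{proof}
The curve $Z$ has at most $24$ components.  One of them, $Y$, contains a set $S$ of $s \ge \varphi(\fn)/24$ of the points $(kP,kP')$.  The pullback of the diagonal by $u \times u$ has self-intersection $2\cdot 24^2 = 1152$.  Since effective divisors on an abelian surface are nef, $Y^2 \le 1152$. \medskip

Suppose that $Y$ is not a translate of an elliptic curve.  Then $Y$ is ample, and at most $(Y^2/2)^2$ translations preserve it.  Any other translate meets $Y$ in at most $Y^2$ points.  Letting $v$ run over the group $R\cdot(P,P')$, of order $N\fn$, we find that
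$$s^2 = \sum_v |S \cap (S+v)| \le 1152\,N\fn+576^2s.$$
This is false for large $N\fn$.  Hence Lemma \ref{lem:6} applies to $Y$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
It is enough to prove the local assertion.  Write $\fm = \fn\fp^r$, where $\fp \nmid \fn$, $r \ge 0$, and $N = N\fn$ is large.  If $P$ has annihilator $\fm$, its reduction $\bar P$ has annihilator $\fn$, so $12\bar P \neq O$.  By \eqref{eqn:5.1}, $u(P)$ is a $\fP$-unit with residue $u(\bar P)$.  Thus $A = R_{(\fp)}[u(\fk^*) : \fk^*]$ is a Galois-stable subring of $R_{\KK_\fm,(\fp)}$.  We verify the two conditions of Lemma \ref{lem:1}. \medskip

(a) The inertia group of $\fp$ is $\Gal(\KK_\fm/\KK_\fn)$.  Let $\sigma$ be a period of $A$.  For each of the $h$ curves $E$ choose a point $P$ with annihilator $\fm$, and let $(E',P') = (E,P)^\sigma$.  Since $\sigma$ is a period, $u(k\bar P) = u(k\bar P')$ for all $k \in (R/\fn)^\times$.  Lemma \ref{lem:7} gives an isomorphism $\alpha: \bar E \rightarrow \bar E'$.  I claim that $\alpha$ is $R$-linear for at least one $E$. \medskip

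If $p$ splits, this is Lemma \ref{lem:2}.  Otherwise, choose $\fb$ as in Section \ref{sec:4}, with Artin symbol $\sigma|_\Sigma$.  The $k \in R/\fn$ with $\alpha(k\bar P) = k\bar P'$ form an additive subgroup of some index $i \le 24N/\varphi(\fn)$.  This subgroup contains the ideal $i(R/\fn)$, whose order $N_i$ is at least $N/i^2 \ge \sqrt N$.  So $\alpha$ commutes with $\theta$ on $iR\bar P$, and $\alpha_-$ kills this group.  Since $p \nmid N_i$, it follows from \eqref{eqn:4.2} that $pN_i \mid \deg\alpha_-$.  If no $\alpha$ were $R$-linear, Proposition \ref{prop:1} would give
$$h \le \sum_{i \le 24N/\varphi(\fn)} I(\fb,pN_i) \ll h\,(\log\log N)^2N^{-1/2000}.$$
This is false when $N$ exceeds an absolute constant, and the claim follows. \medskip

An $R$-linear $\alpha$ takes $\bar P$ to $\bar P'$, because $\alpha(k\bar P) = k\bar P'$ for some unit $k$.  By Lemma \ref{lem:2} it lifts to an isomorphism $E \rightarrow E'$.  Since reduction is injective on $E'[\fn]$, the lift takes the $\fn$-component of $P$ to that of $P'$.  Hence $\sigma$ is trivial on $\KK_\fn$. \medskip

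(b) We may assume that $r \ge 1$.  By Galois symmetry it is enough to treat the factor $W_1$ determined by $\fP$.  Write $P = P_1+P_2$, with $P_1 \in E[\fn]$ and $P_2 \in E[\fp^r]$.  By the Hurwitz formula, $u: \bar E \rightarrow \mathbb{P}^1$ is ramified at no more than $48$ points.  As $\varphi(\fn) > 48$, we can choose $P$ so that $\bar P_1$ is not one of them. \medskip

Put $(E,P_1)$ into Tate normal form.  Its coefficients are invariants of the pair, so they lie in $\KK_\fn$.  It is obtained from a model with good reduction by a change of variables whose only denominators are the units $\psi_2(P_1)$ and $\psi_3(P_1)$, and whose scaling factor is a unit.  So it is a model with good reduction over $W$. \medskip

Let $t$ be the parameter of its formal group, and let $\varpi \in R$ be exactly divisible by $\fp$.  The series $[\varpi](t) = \varpi t+\cdots \in W[[t]]$ has Weierstrass degree $N\fp$.  Thus $[\varpi^r](t)/[\varpi^{r-1}](t)$ is a unit times an Eisenstein polynomial, and its root $t_2 = t(P_2)$ is a prime element of the discrete valuation ring $W[t_2]$.  This ring contains $W_1$, because $(E,P)$ is defined over it.  By the choice of $P_1$,
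$$u(P_1+P_2) = c_0+c_1t_2+c_2t_2^2+\cdots, \quad c_k \in W, \ \ c_1 \in W^\times.$$
Hence $W[t_2] = W[u(P)] \subseteq W_1 \subseteq W[t_2]$.  This proves (b) and completes the proof of the Main Theorem.
\end{proof}

\begin{proof}[Proof of the Corollary]
Let $B \subseteq R_L$ be the $R$-algebra generated by the coefficients.  Fix $\fp$ and write $R_{\KK_\fm}\otimes W = \prod W_i$.  The $u(\fk^*)$ generate this algebra, and the residue field of $W$ is infinite.  So a general $W$-linear combination $\gamma$ of the $u(\fk^*)$ has distinct residues in the different $W_i$ and generates each $W_i$ over $W$.  For each $i$ there is then a $c_i \in W$ such that $c_i+\gamma$ is a prime element in $W_i$ and a unit in the other factors. \medskip

The norm of $c_i+\gamma$ to $R_L \otimes W$ lies in $B \otimes W$.  Since all the local extensions are totally ramified, this norm is a prime element in the factor below $W_i$ and a unit in the other factors.  Thus $B_{(\fp)}$ satisfies both conditions of Lemma \ref{lem:1}.
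\end{proof}

\section{The case $\fm = 1$.}
\label{sec:6}

Since $\Sigma/K$ is unramified, Lemma \ref{lem:1} shows that $p \mid i(K)$ if and only if, for some $\fp$ over $p$, there is a nonprincipal ideal $\fb$ with
\begin{equation}
\label{eqn:6.1}
j(\fk\fb^{-1}) \equiv j(\fk) \ (\textrm{mod} \ \fP) \quad \textrm{for all ideal classes} \ \fk.
\end{equation}
Take $\fb$ of least norm in its class.  If \eqref{eqn:6.1} holds, there is an isomorphism $\bar E \rightarrow \bar E'$ for each of the $h$ curves $E$.  By Lemma \ref{lem:2}, none of these is $R$-linear.  So $p$ does not split, and
$$h \le I(\fb,p) \ll hp^{-1/1000}$$
by \eqref{eqn:4.2} and Proposition \ref{prop:1}.  This proves Theorem \ref{thm:1}(a). \medskip

The primes listed in \eqref{eqn:1.2} are those with only one supersingular invariant.  For them \eqref{eqn:6.1} holds with every $\fb$.  The primes listed in \eqref{eqn:1.3} are those for which all supersingular invariants lie in $\mathbb{F}_p$ \cite{o}.  If such a prime ramifies, then $j(\fk\fp^{-1}) \equiv j(\fk)^p \equiv j(\fk)$, and $\fp$ is nonprincipal once $d > 4p$.  So for large $d$, each of \eqref{eqn:1.2} and \eqref{eqn:1.3} implies that $p \mid i(K)$. \medskip

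For the converse we may fix $p$, by part (a), and let implied constants depend on it.  Assume that $p$ is not split and satisfies neither \eqref{eqn:1.2} nor \eqref{eqn:1.3}.  The newforms
$$f = \sum_{n \ge 1} a_nq^n \in S_2(\Gamma_0(p)), \quad a_n = \lambda(n)\sqrt n,$$
correspond to the nonconstant Hecke eigenfunctions $\Phi$ on the set of supersingular invariants, and $\Phi(j^p) = a_p\Phi(j)$ \cite{g}.  By our assumption there is such an $f$, and in the ramified case we can choose it with $a_p = -1$.  Fix these choices.  We have $|\lambda| \le \sigma_0$.

\subsection{Proof of Theorem \ref{thm:1}(b).}

For a character $\xi$ of the class group let
$$L(s,f,\xi) = L^{(p)}(2s,\chi)\sum_{\fa}\frac{\lambda(N\fa)\xi(\fa)}{N\fa^s},$$
where the superscript removes the Euler factor at $p$.  Put $\mathcal{Q} = d\sqrt{N\fp}/4\pi^2$.  The function $\mathcal{Q}^s\Gamma(s+\frac12)^2L(s,f,\xi)$ is entire, and is multiplied by a sign $\epsilon$ under $s \rightarrow 1-s$.  Here $\epsilon = 1$ if $p$ is inert, and $\epsilon = a_p\xi(\fp) = -\xi(\fp)$ if $p$ is ramified.  When $\epsilon = 1$, the formula of Gross \cite{g}, in the general form \cite[Thm. 1.2]{cst}, states that $L(\frac12,f,\xi)$ is a positive multiple of
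$$\Big|\sum_\fk \xi(\fk)\,\Phi(j(\fk) \bmod \fP)\Big|^2.$$
When $\epsilon = -1$ the central value is zero.  Thus \eqref{eqn:6.1} implies that $L(\frac12,f,\xi) = 0$ whenever $\xi(\fb) \neq 1$, and therefore
\begin{equation}
\label{eqn:6.2}
\mathcal{M}(\fb) = \mathcal{M}(1), \quad \textrm{where} \ \ \mathcal{M}(\fc) = \frac1h\sum_\xi \bar\xi(\fc)L(\tfrac12,f,\xi).
\end{equation}
We evaluate both sides.  Sieve bounds for $|\lambda|$ on the values of a binary form are used for a similar purpose in \cite{bbk}. \medskip

By the functional equation, $\mathcal{M}(\fc) = 2S(\fc)$ in the inert case and $\mathcal{M}(\fc) = S(\fc)-S(\fc\fp)$ in the ramified case, where
\begin{align*}
S(\fc) &= \frac12\sum_{(x,y) \neq (0,0)}\frac{\lambda(Q(x,y))}{\sqrt{Q(x,y)}}\,V(Q(x,y)),\\
V(n) &= \frac{1}{2\pi i}\int_{(1)}L^{(p)}(1+2s,\chi)\,\Gamma(1+s)^2\Big(\frac{\mathcal{Q}}{n}\Big)^s\frac{ds}{s}.
\end{align*}
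Here $Q = ax^2+bxy+cy^2$ is the form attached to the class of $\fc$ in Section \ref{sec:4}, so that $a$ is the least norm in that class. \medskip

Write $\mathcal{L} = \log\log d$.  In the standard way, the zero-free half-plane shows that for $\mathrm{Re}\,s \ge 9/10$, the function $\log L(s,\chi)$ differs by $O(1)$ from the sum of $\chi(\ell)\ell^{-s}$ over the primes up to a fixed power of $\log (d(2+|s|))$.  Hence $L(s,\chi) \ll (d|s|)^\varepsilon$ in that region, and $L(s,\chi) \ll |s|\mathcal{L}$ for $\mathrm{Re}\,s \ge 1-2/\mathcal{L}$.  Moving the contour to $\mathrm{Re}\,s = -1/\mathcal{L}$ when $n \le d$ gives
\begin{equation}
\label{eqn:6.3}
V(n) \ll \mathcal{L}^2(1+n/d)^{-1}.
\end{equation}

\noindent {\it The terms with $y = 0$.}  The Hecke relations give
$$\sum_{k \ge 1}\frac{\lambda(ak^2)}{k^s} = \frac{L(s,\mathrm{Sym}^2f)}{\zeta^{(p)}(2s)}\prod_{\ell^v \| a}\frac{\lambda(\ell^v)-\lambda(\ell^{v-2})\ell^{-s}}{1+\ell^{-s}},$$
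where $\lambda(\ell^{-1}) = 0$, and the factor for $\ell = p$ is to be replaced by $\lambda(p)$.  Moving the contour to $\mathrm{Re}\,s = -1/20$, we find that the terms with $y = 0$ sum to $\Omega\,\kappa(a)+O(d^{-1/50})$.  Here
$$\Omega = L^{(p)}(1,\chi)\frac{L(1,\mathrm{Sym}^2f)}{\zeta^{(p)}(2)} \gg \frac{1}{\mathcal{L}},$$
and $\kappa$ is multiplicative, with $\kappa(p) = a_p/p$ and
$$\kappa(\ell^v) = \frac{\lambda(\ell^v)-\lambda(\ell^{v-2})/\ell}{\ell^{v/2}(1+1/\ell)}, \quad \ell \neq p.$$
Since $|\lambda(\ell^v)-\lambda(\ell^{v-2})| \le 2$ and $|\lambda(\ell^{v-2})| \le v-1$, we have $|\kappa(\ell^v)| \le \ell^{-v/2}(1+v\frac{\ell-1}{\ell+1})$.  It follows that
\begin{equation}
\label{eqn:6.4}
|\kappa(a)| \le \tfrac{2}{3}\sqrt2 < 1 \ \ \textrm{for} \ a > 1, \qquad \kappa(a) \rightarrow 0 \ \ \textrm{as} \ a \rightarrow \infty.
\end{equation}

\noindent {\it The terms with $y \neq 0$.}  Consider those with $T/2 < Q \le T$.  Then $T \ge d/4a \gg a$ and $|y| \le 2\sqrt{aT/d}$, and for each $y$ the variable $x$ lies in an interval of length $H = 2\sqrt{T/a}$.  So there are $O(T/\sqrt d)$ terms.  By \eqref{eqn:6.3} and the divisor bound, the ranges $T \le d^{0.99}$ and $T \ge d^{1.01}$ contribute $O(d^{-1/250})$. \medskip

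In the remaining range apply Lemma \ref{lem:4}, for each $y$, to $Q(x,y)$ divided by its content.  Take $g = \sigma_0$ at the primes dividing $y$, and $g = |\lambda|$ at the others.  We have $\rho(\ell) = 1+\chi(\ell)$ for $\ell \nmid 2ady$, and $\beta(2ady) \ll \mathcal{L}$.  The content divides $(a,y)^2$, so removing it costs a factor of at most $\sigma_0((a,y))^2$.  The mean of this factor over $y$ is at most $\sum_{k \mid a}\sigma_0(k^2)/k \ll \mathcal{L}^{O(1)}$.  Summing over $y$ and over dyadic $T$, we see that this range contributes
\begin{equation}
\label{eqn:6.5}
\ll \mathcal{L}^{O(1)}\exp\Big(\sum_{\ell \le d}\frac{(1+\chi(\ell))(|\lambda(\ell)|-1)}{\ell}\Big).
\end{equation}

A form of prime level has no complex multiplication.  So by the Sato--Tate theorem \cite{st}, $|\lambda(\ell)|$ has mean $8/3\pi < 0.85$.  Call $d$ {\it bad} for $f$ if
\begin{equation}
\label{eqn:6.6}
\sum_{\ell \le d}\frac{\chi(\ell)(|\lambda(\ell)|-1)}{\ell} > \frac{1}{10}\log\log d.
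\end{equation}
If $d$ is not bad, then \eqref{eqn:6.5} is $O((\log d)^{-1/20})$, and hence
$$S(\fc) = \Omega\,(\kappa(a)+o(1)) \quad \textrm{as} \ d \rightarrow \infty,$$
uniformly in $\fc$.  In the inert case this contradicts \eqref{eqn:6.2}, by \eqref{eqn:6.4}. \medskip

In the ramified case $\kappa(p) = -1/p$, so $\mathcal{M}(1) = \Omega\,(1+1/p+o(1))$.  Let $\fa$ be an integral ideal of least norm $a_0$ in the union of the classes of $\fb$ and $\fb\fp$.  If $a_0 > d^{1/4}$, then $\mathcal{M}(\fb) = o(\Omega)$.  Otherwise, note that $\fp \nmid \fa$ by minimality.  Then $\fa\fp$ is primitive of norm less than $\sqrt d/2$, so it has the least norm in the other class.  Thus
$$\mathcal{M}(\fb) = \Omega\,\big(\pm(1+1/p)\kappa(a_0)+o(1)\big).$$
If $a_0 = 1$, then $\fb \sim \fp$ and the sign is negative.  In every case \eqref{eqn:6.2} fails.  So the criterion of Theorem \ref{thm:1}(b) holds for all large $d$ which are not bad for any of the finitely many forms $f$. \medskip

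It remains to count the bad $d$.  Let $d_1,\dots,d_r$ be bad for $f$, with $U \le \log\log d_i \le 2U$ and characters $\chi_i$.  Use the inner product $\sum v(\ell)v'(\ell)/\ell$, taken over the primes with $\log\log\ell \le 2U$.  Let $v_i$ be $\chi_i$, cut off at $d_i$.  The vectors $v_i$ and $|\lambda|-1$ have squared length $O(U)$.  For $i \neq k$, \eqref{eqn:3.1} applied to $\chi_i\chi_k$ gives $\langle v_i,v_k\rangle \ll \log U$.  Summing \eqref{eqn:6.6} over $i$ and using Cauchy's inequality yields
$$(rU)^2 \ll U\,(rU+r^2\log U).$$
So $r \ll 1$ for large $U$.  The range $d \le X$ is covered by $O(\log\log\log X)$ such intervals, together with a bounded one.  This proves part (b). $\square$

\subsection{Proof of Theorem \ref{thm:1}(c).}
\label{sec:6.2}

For a maximal order in the quaternion algebra ramified at $p$ and $\infty$, the mixing conjecture \cite{mv,kh,bbk,kim} takes the following form. \medskip

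\noindent (M) {\it Fix $p$.  Let $K$ vary over fields in which $p$ does not split, and let the least norm of an integral ideal in the class of $\fb$ tend to infinity.  Then the $h$ pairs $(j(\fk),j(\fk\fb^{-1}))$ modulo $\fP$ become equidistributed for $\mu \times \mu$, where $\mu$ gives each supersingular curve a mass proportional to $1/|\mathrm{Aut}(\bar E)|$.} \medskip

Assume (M), keep $p$, $f$ and $\Phi$ as above, and suppose that \eqref{eqn:6.1} holds with $d$ large.  It then holds for every power of $\fb$.  There are at least two supersingular invariants, so by (M) the least norms in the classes of all the $\fb^k$ are bounded by a constant $B$.  Fix $k$ with $2^k > B$.  If $\fb$ had a split prime factor, the primitive part of $\fb^k$ would have norm between $2^k$ and $B^k$.  For large $d$ this would be the least norm in its class, which is impossible.  Hence $\fb = \fn$ or, in the ramified case, $\fb = \fn\fp$.  Here $\fn^2 = (N)$, and $N \le B$ is a product of distinct ramified primes other than $p$. \medskip

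Let $\bar E$ be any supersingular curve and $G$ any cyclic subgroup of order $N$.  The ring $R$ embeds locally everywhere in the Eichler order $\End(\bar E,G)$.  By the theorem of Duke and Schulze-Pillot on ternary forms \cite{ds}, it embeds in this order when the fundamental discriminant $-d$ is large.  The $R$-stable group $G$ must then be $\bar E[\fn]$.  By Deuring's lifting theorem, $\bar E$ with this action of $R$, or with its conjugate, is the reduction of a CM curve.  So \eqref{eqn:6.1} gives $j(\bar E/G) = j(\bar E)$ if $\fb = \fn$, and $j(\bar E/G)^p = j(\bar E)$ if $\fb = \fn\fp$. \medskip

Apply $\Phi$ and sum over $G$.  We find that $\prod_{\ell \mid N}(\ell+1)$ equals $a_N$ in the first case and $-a_N$ in the second.  For $N > 1$ this contradicts $|a_\ell| \le 2\sqrt\ell$.  For $N = 1$ only the second case occurs, and it gives $1 = -1$.  This completes the proof of Theorem \ref{thm:1}. $\square$

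\end{document}
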